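# Removing the Exponent from the Duality of Metric Entropy: A Variational Approach and the Milman–Szarek Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The duality problem for metric entropy asks whether covering a convex body $K$ by Euclidean balls is as hard as covering the ball $B$ by copies of the polar body $K^\circ$. Artstein, Milman and Szarek proved that it is, up to a constant dilation and a constant power of the covering number. In this paper, we show that no power is needed: $N(B,CK^\circ)\le N(K,B)\le N(B,C^{-1}K^\circ)$ for every symmetric convex body, with $C$ universal. Thus an operator into or out of a Hilbert space and its adjoint have comparable entropy numbers at every index. The main step is a structure theorem: if a convex set has local entropy $d$, then its global entropy is $O(d)$ once $O(d)$ directions are projected out. We find these directions by solving a variational problem for a Gaussian denoising model. Finally, we disprove the Geometric Lemma, which Milman and Szarek conjectured as a route to duality, and determine the exact order by which it fails.

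## 1 Introduction

Covering numbers measure the size of a set in approximation theory, probability and statistics. For $A,D\subset\mathbb R^n$, let $N(A,D)$ be the least number of translates of $D$ that cover $A$. A covering problem for convex bodies is often easier to analyze after passing to polars, so it matters how much is lost on the way.

This question goes back to Pietsch (1972). Its central case concerns the Euclidean unit ball $B$, a symmetric convex body $K$, and the polar $K^\circ=\{y:\langle x,y\rangle\le1\text{ for all }x\in K\}$. König and Milman (1987) showed that $N(K,B)$ and $N(B,K^\circ)$ agree up to a factor exponential in the dimension. Tomczak-Jaegermann (1987) and Bourgain et al. (1989) compared the two sides in an averaged sense over scales. Milman and Szarek (2000) reduced the problem to a conjecture about polytopes with few vertices, which they called the Geometric Lemma and proved up to a polylogarithmic factor. Building on that estimate, Artstein, Milman and Szarek (2004) obtained universal constants $a,b\ge1$ such that
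$$
N(B,aK^\circ)^{1/b}\le N(K,B)\le N(B,a^{-1}K^\circ)^{b}. \tag{1.1}
$$
Their argument gives any $b>2$, with $a$ depending on $b$, and we know of no improvement. Artstein, Milman, Szarek and Tomczak-Jaegermann (2004) extended (1.1) to $K$-convex spaces, again with an exponent.

The exponent is harmless if $\log N(K,tB)$ behaves like a power of $1/t$, because a dilation then absorbs it. It is a real loss if the entropy behaves like a power of $\log(1/t)$, as it does for classes of analytic functions. In that regime (1.1) does not determine even the order of the accuracy attainable with a given number of points. This leaves two questions: (1) can one take $b=1$, and (2) is the Geometric Lemma true?

### 1.1 A first look at the results

**Duality without an exponent.** We answer the first question affirmatively (Theorem 1). The value $b=1$ is optimal, as long intervals in $\mathbb R$ show.

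**Splitting via a variational problem.** The proof separates $K$ into a low-dimensional part, where volume estimates apply, and a part of small entropy (Theorem 2). The strategy resembles the analysis of the SLOPE estimator by Bu, Klusowski, Rush and Su (2021). They control a count, the number of false discoveries, through a Gaussian denoising problem whose mean squared error cannot exceed a fixed budget. They then optimize a function-valued tuning parameter under an order constraint. The optimizer satisfies an Euler–Lagrange equation where the constraint is slack and is constant where it binds.

For us, the count is a covering number, the budget is the local entropy, and the tuning parameter is a signal-to-noise matrix $Q\preceq\mathrm{Id}$. The directions in which the constraint is slack form the low-dimensional part. We use no theorem from their paper.

**Failure of the Geometric Lemma.** The second question has a negative answer. For polytopes with $e^k$ vertices, the conjectured bound fails by a factor of order exactly $\log k$ (Theorem 3).

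### 1.2 Organization

Section 2 states the main results, and Section 3 collects the tools that we quote. Section 4 proves the splitting theorem, from which Section 5 derives duality. Section 6 raises some further questions. The proofs concerning the Geometric Lemma are in the appendix.

## 2 Main results

Throughout, $Z$ is a standard Gaussian vector, $P_E$ is the orthogonal projection onto a subspace $E$, and $c,C,C_0,\dots$ are positive universal constants. A set is *$t$-separated* if its distinct points are at distance greater than $t$. We write $M(A,t)$ for the largest size of a $t$-separated subset of $A$ in the Euclidean norm.

### 2.1 Duality without an exponent

**Theorem 1 (Duality).** *For every $n$ and every symmetric convex body $K\subset\mathbb R^n$,*
$$
N(B,CK^\circ)\le N(K,B)\le N(B,C^{-1}K^\circ).
$$

For a bounded operator $u$ between real Banach spaces, let $\varepsilon_m(u)$ be the infimum of the radii $t$ such that $m$ balls of radius $t$ cover the image of the unit ball. The usual entropy numbers are $e_k=\varepsilon_{2^{k-1}}$.

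**Corollary 2.1.** *If the domain or the target of $u$ is a Hilbert space, then for every $m\ge1$,*
$$
C^{-1}\varepsilon_m(u)\le\varepsilon_m(u^*)\le C\varepsilon_m(u).
$$

For comparison, (1.1) relates $e_k(u)$ to $e_{k'}(u^*)$ only for $k'$ of about $bk$ or $k/b$. If $e_k(u)\asymp e^{-\sqrt k}$, for example, it leaves the constant in the exponent of $e_k(u^*)$ undetermined. Corollary 2.1 gives $e_k(u^*)\asymp e^{-\sqrt k}$.

### 2.2 Splitting off a subspace

The *local entropy* of a compact convex set $K$ at scale $r$ is
$$
d(r)=\log\max_{x\in K}M\big(K\cap(x+16rB),\,r\big).
$$

**Theorem 2 (Splitting).** *Let $K\subset\mathbb R^n$ be compact and convex, and let $0<r<\operatorname{diam}K$. There is a subspace $E$ such that*
$$
\dim E\le C_0\,d(r)\qquad\text{and}\qquad\log N(P_{E^\perp}K,\,C_0rB)\le C_0\,d(r).
$$

Covering $K$ one scale at a time costs up to $d(r)$ for each scale between $r$ and $\operatorname{diam}K$. Theorem 2 says that this accumulation is confined to $O(d(r))$ directions. It resembles the weak polynomial Freiman–Ruzsa theorem over the integers (Gowers et al., 2025), in which small doubling forces a large subset to have low dimension.

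### 2.3 On the Geometric Lemma

Let $w(A)=\mathbb E\sup_{x\in A}\langle Z,x\rangle$. For $k\ge1$, call a polytope $K$ *$k$-simple* if it has at most $e^k$ vertices and $N(K,B)\le e^k$. The Geometric Lemma asserts that every such polytope satisfies $w(K\cap B)\le C\sqrt k$. The estimate used to prove (1.1) has an additional factor of order $(\log R)^3$ when $K\subset RB$.

**Theorem 3 (Sharp form of the Geometric Lemma).** *Let $k\ge1$ and $1\le R\le\infty$. Every $k$-simple polytope $K\subset RB$ that meets $B$ satisfies*
$$
w(K\cap B)\le C\sqrt k\,\log(1+\min\{k,R\}).
$$
*In a suitable dimension, some symmetric $k$-simple polytope $K\subset RB$ satisfies the reverse inequality with $c$ in place of $C$.*

A weaker form of the conjecture says that a $k$-simple polytope in $\mathbb R^n$ cannot contain $\frac12B$ unless $k\ge cn$. This also fails.

**Corollary 2.2.** *Fix $0<\eta<1$. For $n\ge2$, the least $k$ for which some $k$-simple polytope in $\mathbb R^n$ contains $\eta B$ has order $n/\log^2n$, with constants depending only on $\eta$.*

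Theorems 1 and 2 do not depend on these two results.

## 3 Preliminaries for proofs

Two elementary facts hold in every norm and will be used without comment. A maximal $t$-separated subset is a $t$-net. A set covered by $m$ balls of radius $t$ has no $2t$-separated subset with more than $m$ points.

Contracting $K$ toward the center $x$ shows that $d(r)$ is nonincreasing in $r$. If $r<\operatorname{diam}K$, then $K$ contains two points at a distance in $(r,16r]$, so $d(r)\ge\log2$.

For a symmetric convex body $L$ in a Euclidean space $V$, put
$$
H_L(t)=\log N(L,tB),\qquad H_L^*(t)=\log N(B,tL^\circ),
$$
with the ball and the polar taken in $V$. Both functions are zero if $V=\{0\}$.

**Fact 3.1 (Artstein, Milman and Szarek, 2004).** *There are universal $a,b\ge1$ such that $H_L^*(at)\le bH_L(t)$ and $H_L(at)\le bH_L^*(t)$ for all $L$ and $t>0$.*

**Fact 3.2 (König and Milman, 1987).** *There is a universal $c_0$ such that $|H_L(t)-H_L^*(t)|\le c_0\dim V$ for all $L$ and $t>0$.*

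Next, let $X$ be a finitely supported random vector independent of $Z$. For $Q\succeq0$, define the mutual information and the mean posterior covariance
$$
I_X(Q)=I(X;Q^{1/2}X+Z),\qquad\Sigma_X(Q)=\mathbb E\operatorname{Cov}(X\mid Q^{1/2}X+Z).
$$

**Fact 3.3 (Guo, Shamai and Verdú, 2005; Reeves, Pfister and Dytso, 2018).** *The function $I_X$ is continuous. On positive definite matrices it is continuously differentiable, with gradient $\frac12\Sigma_X(Q)$.*

Adding noise can only increase the mean posterior covariance. Hence $\Sigma_X(Q)\preceq\operatorname{Cov}X$, and $s\mapsto\Sigma_X(sQ)$ is nonincreasing in the semidefinite order. We define the *information matrix*
$$
\mathcal J(X)=\int_0^1\Sigma_X(s\,\mathrm{Id})\,ds.
$$
Monotonicity and Fact 3.3 give
$$
\operatorname{tr}\Sigma_X(\mathrm{Id})\le\operatorname{tr}\mathcal J(X)=2I(X;X+Z). \tag{3.1}
$$

Finally, the minimax risk of a set $L\subset\mathbb R^n$ is
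$$
\mathcal R(L)=\inf_{\widehat\theta}\sup_{\theta\in L}\mathbb E\|\widehat\theta(\theta+Z)-\theta\|^2 .
$$
For $\gamma\ge1$ we have $\mathcal R(\gamma L)\le\gamma^2\mathcal R(L)$. Indeed, one can divide the observation by $\gamma$, add independent noise to restore unit variance, and average the resulting estimator over that noise.

## 4 Splitting via a variational problem

This section proves Theorem 2. Write $d=d(r)\ge\log2$, and rescale $K$ and $r$ together so that $r=\sqrt d$.

We first show that denoising over $K$, or over any linear contraction of $K$, costs $O(d)$. Next, we show that this budget controls the mutual information of a prior whenever no single direction carries much of it. The variational problem then puts an arbitrary prior into such a position.

### 4.1 The risk budget

**Lemma 4.1.** *If $T:\mathbb R^n\to\mathbb R^n$ is linear and $\|T\|\le1$, then $\mathcal R(TK)\le1280\,d$.*

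The first step below adapts the covering argument of Ruzsa (1999). The second is the standard local entropy bound of Le Cam (1973) and Birgé (1983); see also Neykov (2023).

*Proof.* We claim that
$$
M\big(TK\cap(\theta+\rho B),\,\rho/2\big)\le e^d\qquad\text{for all }\theta\in TK,\ \rho\ge8r. \tag{4.1}
$$
After a translation, $0\in K$ and $\theta=0$. Let $K'=\{x\in K:\|Tx\|\le\rho\}$, and suppose that $x_1,\dots,x_m\in K'$ have $\rho/2$-separated images. Let $F$ be a maximal $2\rho$-separated subset of $K'$.

The points $x_i/2+v/16$, for $i\le m$ and $v\in F$, lie in $K'$ and are $\rho/8$-separated. For equal indices $i$, this follows from the choice of $F$. For distinct indices, their images under $T$ are at distance greater than $\rho/4-2\rho/16=\rho/8$. The $|F|$ balls of radius $2\rho$ centered in $F$ cover these $m|F|$ points, so one ball contains at least $m$ of them. Thus $m\le e^{d(\rho/8)}\le e^d$, which proves (4.1).

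Now put $\epsilon=16r$. Let $\widehat\theta$ be a point nearest to the observation in a fixed maximal $\epsilon$-separated subset of $TK$. Applying (4.1) repeatedly, from radius $2^{l+1}\epsilon$ down to radius $\epsilon/2$, shows that at most $e^{(l+2)d}$ net points lie within $2^{l+1}\epsilon$ of $\theta$.

Choose a net point $\theta_0$ within $\epsilon$ of $\theta$. If $\widehat\theta=v$ and $\|v-\theta\|>2\epsilon$, then
$$
\frac{\langle Z,v-\theta_0\rangle}{\|v-\theta_0\|}\ge\frac{\|v-\theta\|^2-\epsilon^2}{2(\|v-\theta\|+\epsilon)}\ge\frac{\|v-\theta\|}4 .
$$
Since $\epsilon^2=256d$, a union bound gives, for $l\ge1$,
$$
\mathbb P\big(2^l\epsilon<\|\widehat\theta-\theta\|\le2^{l+1}\epsilon\big)\le e^{(l+2)d-8\cdot4^ld}\le e^{-4^l}.
$$
The risk is therefore at most $4\epsilon^2+\sum_{l\ge1}4^{l+1}e^{-4^l}\epsilon^2\le5\epsilon^2$. ∎

### 4.2 Superposing the scales

By (3.1), mutual information adds up estimation errors over all lower signal-to-noise ratios. The next lemma uses convexity to make these errors appear in a single denoising problem.

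**Lemma 4.2.** *Let $X$ be finitely supported on a convex set $L$. If $\mathcal J(X)\preceq\mathrm{Id}$, then*
$$
\operatorname{tr}\mathcal J(X)\le105\,\mathcal R(L).
$$

The proof is a covariance bound in the style of Weinstein and Weiss (1988), and its test vector is suggested by the inequality of Stam (1959). The difference is that the summands share the noise instead of dividing it among themselves.

*Proof.* Put $A_j=4^{-j}\Sigma_X(4^{-j}\mathrm{Id})$ for $j\ge1$. Monotonicity of $\Sigma_X$ on the intervals between consecutive powers of $4$ gives
$$
\mathcal J(X)\preceq3\sum_{j\ge1}A_j,\qquad\sum_{j\ge1}A_j\preceq\tfrac43\mathcal J(X)\preceq\tfrac43\mathrm{Id}. \tag{4.2}
$$
Fix $J\ge2$ and let $\tau=\sum_{j\le J}\operatorname{tr}A_j$. It suffices to prove that $\tau\le35\,\mathcal R(L)$.

*The prior.* Let $\alpha=(j,i)$ range over $1\le j\le J$ and $1\le i\le2^j$. Take independent copies $X_\alpha$ of $X$, independent of $Z$, and set
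$$
a_\alpha=2^{-j/2},\qquad U_\alpha=2^{-j}X_\alpha,\qquad W=\sum_\alpha a_\alpha U_\alpha,\qquad Y=W+Z.
$$
By convexity, $W\in\gamma L$, where $\gamma=\sum_{j\le J}2^{-j/2}\in[1,1+\sqrt2]$. Hence
$$
\mathbb E\|W-\mathbb E[W\mid Y]\|^2\le(1+\sqrt2)^2\,\mathcal R(L). \tag{4.3}
$$

*The test vector.* Take further independent standard Gaussian vectors $G_\alpha$, and define
$$
Z_\alpha=a_\alpha Z+\sqrt{1-a_\alpha^2}\,G_\alpha,\qquad V_\alpha=U_\alpha+Z_\alpha,
$$
$$
\Delta_\alpha=U_\alpha-\mathbb E[U_\alpha\mid V_\alpha],\qquad\xi=\sum_\alpha a_\alpha\Delta_\alpha .
$$
Each $Z_\alpha$ is standard Gaussian and independent of $U_\alpha$. Therefore
$$
\mathbb E\Delta_\alpha\Delta_\alpha^\top=\mathbb E\Delta_\alpha U_\alpha^\top=A_j,\qquad\mathbb E\Delta_\alpha Z_\alpha^\top=\mathbb E\Delta_\alpha(V_\alpha-U_\alpha)^\top=-A_j. \tag{4.4}
$$
The jointly Gaussian vectors $Z-a_\alpha Z_\alpha$ and $Z_\alpha$ are uncorrelated. It follows that
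$$
Y-a_\alpha V_\alpha=\sum_{\beta\ne\alpha}a_\beta U_\beta+(Z-a_\alpha Z_\alpha)
$$
is independent of $(U_\alpha,Z_\alpha)$. Conditioning first on $(V_\alpha,\,Y-a_\alpha V_\alpha)$ gives $\mathbb E[\Delta_\alpha\mid Y]=0$, and so $\mathbb E[\xi\mid Y]=0$. Moreover, $\Delta_\alpha$ is centered and independent of $U_\beta$ for $\beta\ne\alpha$. Consequently,
$$
\mathbb E\langle W-\mathbb E[W\mid Y],\,\xi\rangle=\mathbb E\langle W,\xi\rangle=\sum_{j\le J}2^j\cdot2^{-j}\operatorname{tr}A_j=\tau. \tag{4.5}
$$

*The size of the test vector.* The $\Delta_\alpha$ are conditionally independent given $Z$. Thus
$$
\mathbb E\|\xi-\mathbb E[\xi\mid Z]\|^2\le\sum_\alpha a_\alpha^2\,\mathbb E\|\Delta_\alpha\|^2=\tau.
$$
To bound the conditional mean, expand $f_j(z)=\mathbb E[\Delta_\alpha\mid Z_\alpha=z]$ in Hermite polynomials. Its constant term is zero. By (4.4), its linear term is $-A_jz$ and its squared $L^2$ norm is at most $\operatorname{tr}A_j$.

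We have $\mathbb E[\Delta_\alpha\mid Z]=\mathbb E[f_j(Z_\alpha)\mid Z]$, and this conditioning multiplies the Hermite component of degree $q$ by $a_\alpha^q$. Hence
$$
\mathbb E[\Delta_\alpha\mid Z]=-2^{-j/2}A_jZ+g_j(Z),\qquad\|g_j\|_{L^2}\le2^{-j}\sqrt{\operatorname{tr}A_j}.
$$
Sum over $\alpha$ with weights $a_\alpha$. By (4.2) and the Cauchy–Schwarz inequality,
$$
\|\mathbb E[\xi\mid Z]\|_{L^2}\le\Big\|\sum_{j\le J}A_j\Big\|_{\rm HS}+\sum_{j\le J}2^{-j/2}\sqrt{\operatorname{tr}A_j}\le\Big(\frac2{\sqrt3}+1\Big)\sqrt\tau .
$$
Altogether, $\mathbb E\|\xi\|^2\le6\tau$. Applying Cauchy–Schwarz to (4.5) and using (4.3), we obtain $\tau\le6(1+\sqrt2)^2\mathcal R(L)\le35\,\mathcal R(L)$. ∎

### 4.3 Characterizing the optimal signal-to-noise matrix

Set $\kappa=105\cdot1280\,d$.

**Lemma 4.3.** *For every $X$ finitely supported on $K$, there is a subspace $E$ such that, with $U=P_{E^\perp}X$,*
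$$
\dim E\le\kappa\qquad\text{and}\qquad I(U;U+Z)\le\kappa/2.
$$

*Proof.* Consider the variational problem
$$
\min_{0\prec Q\preceq\mathrm{Id}}\ \Phi(Q),\qquad\Phi(Q)=2\int_0^1I_X(sQ)\,\frac{ds}s-\log\det Q. \tag{4.6}
$$
The determinant plays the same role as in the positions of Lewis (1979). The integral converges because $I_X(sQ)\le\frac s2\operatorname{tr}(Q\operatorname{Cov}X)$. By Fact 3.3 and dominated convergence, $\Phi$ is continuously differentiable on positive definite matrices. Since $\Phi(Q)\ge-\log\det Q$, its sublevel sets in the feasible region are compact.

Let $Q$ be a minimizer, and put
$$
\Lambda=-\nabla\Phi(Q)=Q^{-1}-\int_0^1\Sigma_X(sQ)\,ds.
$$
Every direction $-vv^\top$ is feasible at $Q$, which gives $\Lambda\succeq0$. The direction $\mathrm{Id}-Q$ is also feasible, which gives $\operatorname{tr}\Lambda(\mathrm{Id}-Q)\le0$. Both factors are positive semidefinite, so we obtain the complementary slackness condition
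$$
\Lambda(\mathrm{Id}-Q)=0.
$$

Let $E$ be the range of $\mathrm{Id}-Q$. Then $\Lambda$ vanishes on $E$, while $Q$ is the identity on $E^\perp$. Thus $Q^{1/2}\Lambda Q^{1/2}=\Lambda$, and
$$
\mathcal J(Q^{1/2}X)=Q^{1/2}\Big(\int_0^1\Sigma_X(sQ)\,ds\Big)Q^{1/2}=\mathrm{Id}-\Lambda .
$$
This positive semidefinite matrix is at most $\mathrm{Id}$ and equals the identity on $E$. Lemma 4.2 with $L=Q^{1/2}K$, followed by Lemma 4.1, yields
$$
\dim E\le\operatorname{tr}\mathcal J(Q^{1/2}X)=2I_X(Q)\le\kappa .
$$
Finally, $P_{E^\perp}(Q^{1/2}X+Z)=U+P_{E^\perp}Z$, and $P_EZ$ is independent of $(U,P_{E^\perp}Z)$. Data processing gives $I(U;U+Z)\le I_X(Q)$. ∎

### 4.4 From one prior to the whole set

*Proof of Theorem 2.* Let $S$ be a maximal $2r$-separated subset of $K$. The balls of radius $2r$ centered in $S$ cover $K$, so
$$
M(K,r)\le e^d|S|. \tag{4.7}
$$
Apply Lemma 4.3 with $X$ uniform on $S$, and write $P=P_{E^\perp}$.

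Let $U'$ be a conditionally independent copy of $U$ given $U+Z$. By (3.1), $\mathbb E\|U-U'\|^2\le2\kappa$. Hence the event $\{\|U-U'\|\le2\sqrt\kappa\}$ has probability at least $1/2$. Let $q$ be its probability under the product of the two marginals. Data processing for relative entropy gives
$$
\tfrac12\log(1/q)-\log2\le I(U;U')\le\kappa/2,
$$
so $q\ge e^{-\kappa}/4$. Averaging over the second coordinate, we find $S'\subset S$ such that $|S'|\ge e^{-\kappa}|S|/4$ and $PS'$ lies in a ball of radius $2\sqrt\kappa$.

Now suppose that $x_1,\dots,x_m\in K$ have $(4\sqrt\kappa+2r)$-separated projections. The points $(x_i+v)/2$, for $v\in S'$, lie in $K$ and are $r$-separated. For equal indices this follows from the separation of $S$, and for distinct indices it follows by applying $P$. By (4.7), $m|S'|\le e^d|S|$. Therefore
$$
N\big(PK,(4\sqrt\kappa+2r)B\big)\le4e^{d+\kappa}.
$$
Since $r=\sqrt d$, $d\ge\log2$, and $\kappa/d$ is universal, the theorem follows. ∎

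## 5 Duality without an exponent

In this section $K$ is a symmetric convex body, $H=H_K$ and $H^*=H_K^*$. For a subspace $E$, write
$$
K_1=P_EK,\qquad K_2=P_{E^\perp}K,\qquad K_0=K\cap E^\perp .
$$
Then $K_1^\circ=K^\circ\cap E$ and $K_2^\circ=K^\circ\cap E^\perp$. Theorem 2 turns the multiplicative error in Fact 3.1 into an additive error of order $d(r)$. A bounded change of scale will then pay for that error.

### 5.1 Duality up to the local entropy

**Lemma 5.1.** *There is a universal $C_1\ge1$ with the following property. If $r<\operatorname{diam}K$ and $E$ is the subspace given by Theorem 2 at scale $r$, then*
$$
H^*(C_1r)\le H(r)+C_1d(r), \tag{5.1}
$$
$$
H(C_1r)\le H_{K_1}^*(r)+C_1d(r). \tag{5.2}
$$

*Proof.* We have $B\subset(B\cap E)+(B\cap E^\perp)$. Adding coverings of the two summands and using Facts 3.1 and 3.2, we get
$$
H^*\big((1+aC_0)r\big)\le H_{K_1}^*(r)+H_{K_2}^*(aC_0r)\le H_{K_1}(r)+(c_0+b)C_0d(r).
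$$
Projecting a covering shows that $H_{K_1}(r)\le H(r)$, which proves (5.1). In the same way, $K\subset K_1+K_2$ gives
$$
H\big((1+C_0)r\big)\le H_{K_1}(r)+H_{K_2}(C_0r)\le H_{K_1}^*(r)+(c_0+1)C_0d(r).\qquad∎
$$

### 5.2 Gaining entropy by changing the scale

**Lemma 5.2.** *For every $r>0$ and integer $j\ge0$, we have $H(132^{-j}r)\ge H(r)+j\,d(r)$.*

*Proof.* Choose an $r$-separated set $S\subset K$ with at least $e^{H(r)}$ points. Choose an $r/33$-separated set $F\subset K$ of diameter at most $32r/33$ with $e^{d(r/33)}\ge e^{d(r)}$ points. The $|S||F|$ midpoints $(x+v)/2$, for $x\in S$ and $v\in F$, lie in $K$ and are $r/66$-separated. Hence $H(r/132)\ge H(r)+d(r)$. Iterate, using the monotonicity of $d$. ∎

This lemma absorbs the error in (5.1). For (5.2) we need a gain in $H^*$, whereas $d$ is defined in terms of $K$. The section $K_0$ supplies the link.

**Lemma 5.3.** *For every subspace $E$ and every $t>0$,*
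$$
H^*(t/4)\ge H_{K_1}^*(t)+H_{K_0}^*(t), \tag{5.3}
$$
$$
H_{K_0}(t/24)\ge d(t)-5\dim E. \tag{5.4}
$$

*Proof.* Let $F_1\subset B\cap E$ and $F_0\subset B\cap E^\perp$ be maximal $t$-separated sets in the norms with unit balls $K_1^\circ$ and $K_0^\circ$, respectively. The points $(y_1+y_0)/2$, with $y_i\in F_i$, lie in $B$. They are $t/2$-separated in the norm $y\mapsto\sup_{x\in K}\langle x,y\rangle$. Indeed, if the components $y_0$ differ, test against $x\in K_0$, which is orthogonal to $E$. Otherwise use the separation of $F_1$. This proves (5.3).

For (5.4), put $L=2K\cap16tB$ and $m=\dim E$. By symmetry of $K$, the body $L$ contains a $t$-separated set of size $e^{d(t)}$. The volume bound gives at most $129^m$ points $x_i\in L$ such that the sets $P_Ex_i+\frac1{64}P_EL$ cover $P_EL$. Every $x\in L$ can therefore be written as
$$
x=x_i+y/64+z,\qquad y\in L,\quad z\in3L\cap E^\perp\subset6K_0 .
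$$
Here $\|y/64\|\le t/4$. Covering $6K_0$ by balls of radius $t/4$, we obtain
$$
e^{d(t)}\le N\big(L,\tfrac t2B\big)\le129^m\,e^{H_{K_0}(t/24)}.
$$
Since $\log129<5$, this proves (5.4). ∎

### 5.3 Completing the proof

*Proof of Theorem 1.* It suffices to find a universal $c>0$ such that, for all $r>0$,
$$
H^*(C_1r)\le H(cr)\qquad\text{and}\qquad H(C_1r)\le H^*(cr). \tag{5.5}
$$
If $r\ge\operatorname{diam}K$, then $K\subset rB$ and $B\subset rK^\circ$, so both left sides vanish. Assume that $r<\operatorname{diam}K$. The first inequality follows from (5.1) and Lemma 5.2 with $j=\lceil C_1\rceil$.

For the second, set
$$
A=bC_1+5C_0,\qquad j=\lceil C_1A\rceil,\qquad s=132^{-j}r/C_1 .
$$

*Case 1: $d(s)\le A\,d(r)$.* Use the subspace given by Theorem 2 at scale $s$. By (5.3), (5.2) and Lemma 5.2,
$$
H^*(s/4)\ge H(C_1s)-C_1d(s)\ge H(r)+(j-C_1A)\,d(r)\ge H(C_1r).
$$

*Case 2: $d(s)>A\,d(r)$.* Use the subspace given by Theorem 2 at scale $r$, and let $t=s/(24a)\le r$. By Fact 3.1 and (5.4),
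$$
H_{K_0}^*(t)\ge\frac{H_{K_0}(s/24)}b\ge\frac{(A-5C_0)\,d(r)}b=C_1d(r).
$$
Then (5.3) and (5.2) give
$$
H^*(t/4)\ge H_{K_1}^*(r)+C_1d(r)\ge H(C_1r).
$$

In both cases $H(C_1r)\le H^*(s/(96a))$. The ratio $s/r$ is universal, so (5.5) follows. ∎

*Proof of Corollary 2.1.* First let $u$ map into a Hilbert space, and let $K$ be the image of the unit ball. Let $m(t)$ be the supremum of the sizes of finite $t$-separated subsets of $K$. Define $m^*(t)$ likewise for the Hilbert unit ball under the seminorm $\|u^*y\|=\sup_{x\in K}\langle x,y\rangle$. For a finite-dimensional body, Theorem 1 gives
$$
m^*(2Ct)\le m(t),\qquad m(2Ct)\le m^*(t). \tag{5.6}
$$

These inequalities extend to general $K$. For the first, take a finite separated set in the Hilbert ball, and choose for each pair a point of $K$ witnessing the separation. Let $K'\subset K$ be the symmetric convex hull of the witnesses. Project the separated set onto the span of $K'$, and apply (5.6) to $K'$. For the second, apply (5.6) to the symmetric convex hull of a finite separated subset of $K$.

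It follows that $\varepsilon_m(u^*)\le4C\varepsilon_m(u)$ and $\varepsilon_m(u)\le4C\varepsilon_m(u^*)$. If instead the domain of $u$ is a Hilbert space, apply (5.6) to $u^*$ and use $\|u^{**}y\|=\|uy\|$. ∎

## 6 Discussion

We have shown that Euclidean entropy duality costs only a constant dilation. The reason is that a convex set can accumulate entropy over many scales only in a few directions, and a variational problem for Gaussian denoising identifies those directions. The Geometric Lemma, by contrast, needs a logarithmic correction.

Several questions remain. Our constants are large, and we do not know the best dilation in Theorem 1. The proof takes (1.1) as an input, so a derivation of duality from Theorem 2 and volume estimates alone would be of interest. Finally, Lemma 4.2 relies on Euclidean geometry, and we prove nothing about pairs in which neither body is an ellipsoid. A natural next case is that of $K$-convex spaces, where duality is known with an exponent.

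## Appendix A: By how much does the Geometric Lemma fail?

### A.1 Upper bound in Theorem 3

We use Maurey's empirical method (Pisier, 1981), rounding to a net after each averaging step.

Let $K\subset RB$ be $k$-simple, with $R<\infty$. There is a $2$-net $F\subset K$ that contains the vertices and has $|F|\le2e^k$. For $v,v'\in F$, fix a point $v\circ v'\in F$ such that the error
$$
\delta(v,v')=(v+v')/2-v\circ v'
$$
has norm at most $2$. Let $\Gamma$ be the maximum of $|\langle Z,y\rangle|/\|y\|$ over the nonzero net points and errors $y$. There are at most $6e^{2k}$ such vectors, so
$$
\mathbb E\Gamma\le\sqrt{2\log(12e^{2k})}\le3\sqrt k.
$$

Fix $Z$ and $x\in K$. Write $x=\mathbb EX_0$ for a random vertex $X_0$. Define $X_l=X_{l-1}\circ X_{l-1}'$, where $X_{l-1}'$ is an independent copy of $X_{l-1}$, and let $\delta_l$ be the error made at this step. Then
$$
x=\mathbb EX_m+\sum_{l\le m}\mathbb E\delta_l .
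$$
The quantities $\sigma_l=(\mathbb E\|X_l-\mathbb EX_l\|^2)^{1/2}$ satisfy $\sigma_0\le R$ and $\sigma_l\le\sigma_{l-1}/\sqrt2+2$. For $m=\lceil2\log_2R\rceil$ we obtain $\sigma_m\le8$, and hence $\mathbb E\|X_m\|\le\|x\|+2m+8$. It follows that $\langle Z,x\rangle\le\Gamma(\|x\|+4m+8)$ for every $x\in K$. Thus, whenever $K$ meets $tB$,
$$
w(K\cap tB)\le3\sqrt k\,\big(t+4\lceil2\log_2R\rceil+8\big). \tag{A.1}
$$

It remains to replace $R$ by a multiple of $k$. Translate a point of $K\cap B$ to the origin. It then suffices to bound $w(K\cap2B)$ when $0\in K$.

Let $D=\lceil2k\rceil\le3k$. Suppose that there were $x_1,\dots,x_D\in K$, each at distance greater than $2D$ from the span of its predecessors. The points $D^{-1}\sum_{i\in I}x_i$, for $I\subset\{1,\dots,D\}$, would form a $2$-separated subset of $K$. This is impossible, because $2^D>e^k$.

Greedy selection therefore gives a subspace $V$ with $\dim V\le3k$ and $P_{V^\perp}K\subset6kB$. This projection is $k$-simple, and
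$$
w(K\cap2B)\le2\sqrt{3k}+w(P_{V^\perp}K\cap2B).
$$
Applying (A.1) to it completes the proof. ∎

### A.2 Lower bound in Theorem 3

The example is a finite variant of the critical summation operators on trees studied by Lifshits (2012), who discovered that their entropy is smaller than the general estimates for convex hulls predict. We prove the covering bound directly, and then show that the Gaussian width remains large inside the unit ball.

**The polytope.** Fix integers $h\ge J\ge1$. For $1\le j\le J$, put
$$
h_j=4^jh,\qquad q=h_J,\qquad\ell_j=2^{J-j},\qquad t_j=\ell_j^{-2}=h_j/q.
$$
Take a rooted tree of depth $J$ in which each node at level $j-1$ has $2^{h_j}$ children. Level $j$ has at most $2^{4h_j/3}\le e^{h_j}$ nodes. Assign orthonormal vectors $e_v$ to the nonroot nodes, and write $h_v,\ell_v,t_v$ for the values at the level of $v$.

To each path $\omega=(v_1,\dots,v_J)$ from the root to a leaf, associate the vector $x_\omega=\sum_j\ell_je_{v_j}$. Let $L=\operatorname{conv}\{\pm x_\omega\}$. This polytope has at most $2e^q$ vertices and lies in $2^JB$.

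**Its covering number.** Let $x\in L$. There is a probability measure $\mu$ on paths such that $|x_v|\le\ell_v\mu_v$, where $\mu_v$ is the probability of passing through $v$. Keep the coordinates in
$$
\mathcal A=\{v:\mu_v\ge t_v\},
$$
rounding each to a nearest multiple of $1/\ell_v$, and set the others to zero. With $\varphi(\rho)=\min\{\rho,1/\rho\}$ and $\varphi(0)=0$, the squared error is at most
$$
\sum_{v\in\mathcal A}t_v+\sum_{v\notin\mathcal A}\frac{\mu_v^2}{t_v}=\sum_v\mu_v\,\varphi(\mu_v/t_v)=\mathbb E_{\omega\sim\mu}\sum_{j=1}^J\varphi(\mu_{v_j}/t_j). \tag{A.2}
$$
It suffices to bound the last sum on a single path. Along a path, $\mu_{v_j}$ is nonincreasing, so the ratio $\mu_{v_j}/t_j$ falls by a factor of at least $4$ at each step. The terms with ratio at least $1$ sum to at most $4/3$, and so do the others. Hence (A.2) is at most $8/3$.

In particular, $h(\mathcal A):=\sum_{v\in\mathcal A}h_v\le8q/3$. A kept coordinate takes at most $2\ell_v^2+1\le4^J\le e^{h_v}$ values. The number of possible rounded vectors is therefore at most
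$$
\sum_{\mathcal A:\,h(\mathcal A)\le8q/3}e^{h(\mathcal A)}\le e^{8q}\prod_v(1+e^{-2h_v})\le\exp\Big(8q+\sum_je^{-h_j}\Big)\le e^{9q}.
$$
Thus $N(L,2B)\le e^{9q}$, and $K=L/2$ is $9q$-simple.

**Its local width.** Divide the first level into $4^J$ equal groups. Each has $2^{h_1-2J}\ge2^{h_1/2}$ nodes. In each group, choose the node with the largest coordinate $Z_v$. Continue from it to a leaf, always moving to the child with the largest coordinate.

The coordinates compared at each step are independent of the earlier choices. The expected maximum of $m\ge2$ independent standard normals is at least $c\sqrt{\log m}$. Each resulting path therefore satisfies
$$
\mathbb E\langle Z,x_\omega\rangle\ge c\sum_j\ell_j\sqrt{h_j}=cJ\sqrt q .
$$
The $4^J$ chosen vectors have disjoint supports and norm at most $2^J$, so their average lies in $L\cap B$. Consequently $w(K\cap B)\ge cJ\sqrt q/2$.

**The parameters.** Suppose that $k\ge36$ and $R\ge2$. Take the largest $J$ with $2^J\le R$ and $9J4^J\le k$, and let $h=\lfloor k/(9\cdot4^J)\rfloor$. Then $h\ge J\ge c\log(1+\min\{k,R\})$ and $k/18\le q\le k/9$, which gives the claim.

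In the remaining cases the logarithm is bounded. The cross-polytope $\operatorname{conv}\{\pm e_i:i\le\lfloor e^k/2\rfloor\}$ lies in $B$, is $k$-simple, and has width at least $c\sqrt k$. ∎

### A.3 Proof of Corollary 2.2

If a $k$-simple polytope in $\mathbb R^n$ contains $\eta B$, then Theorem 3 gives $\eta\sqrt n\le C\sqrt k\log(1+k)$. Hence $k\ge c(\eta)\,n/\log^2n$.

For the converse, let $k=An/\log^2n$, with $A$ to be chosen large. Take a symmetric $k$-simple polytope $K$ with
$$
W:=w(K\cap B)\ge c\sqrt k\log(1+k).
$$
Cover $K$ by at most $e^k$ balls $x_i+B$ that meet it, and put $T_i=(K-x_i)\cap B$. Since $(T_i-T_i)/2\subset K\cap B$, we have $w(T_i)\le W$.

Let $G$ be a matrix with $n$ rows and independent standard normal entries. For a nonempty compact $T\subset B$, the Chevet–Gordon inequalities (Gordon, 1985) state that
$$
\mathbb E\max_{x\in T}\|Gx\|\le w(T)+\sqrt n,\qquad\mathbb E\min_{\|y\|=1}\max_{x\in T}\langle y,Gx\rangle\ge w(T)-\sqrt n .
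$$
Both random variables are $1$-Lipschitz functions of $G$. Apply the first inequality to each $T_i$ and the second to $K\cap B$. Put $\zeta=\sqrt n+\sqrt{2k+4}$. As $A\to\infty$, we have $\zeta/W\to0$ uniformly in $n\ge2$. Choose $A=A(\eta)$ so that $(W-\zeta)/(W+\zeta)\ge\eta$.

By Gaussian concentration, with probability at least $1-(e^k+1)e^{-k-2}>0$,
$$
(W-\zeta)B\subset GK\subset\bigcup_i\big(Gx_i+(W+\zeta)B\big).
$$
For such a matrix $G$, the polytope $GK/(W+\zeta)\subset\mathbb R^n$ is $k$-simple and contains $\eta B$. ∎
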